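# Consistency analysis of cross-validated learning in sparse M-estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** $K$-fold cross-validation is the standard way to choose the regularization parameter of an $\ell_1$-penalized M-estimator. In high dimensions, and for losses other than the square loss, it has been open whether the estimator refitted with this parameter is accurate. We view cross-validation as a bilevel problem and locate the learned parameter itself. We treat sub-Gaussian covariates and convex losses that need not be differentiable, including logistic, probit and quantile regression. With $p$ covariates, sparsity $s$ and $n\gtrsim s\log^2(ep/s)$ observations, the refitted estimator attains the optimal $\ell_2$ and $\ell_1$ rates and has $O(s)$ nonzero entries. For strong signals, the learned parameter is asymptotically $\sqrt{K/(K-1)}$ times an explicit critical value.

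This factor decides which variables are selected. If the irrelevant covariates are independent of the rest, the false discovery proportion tends to zero. If moreover the loss is differentiable and $s=p^{\alpha+o(1)}$, the probability of no false discovery tends to one for $\alpha<1/K$ and to zero for $\alpha>1/K$. In particular, the cross-validated Lasso can be selection consistent with a fixed number of folds.

**Keywords**: bilevel optimization, cross-validation, statistical consistency, quantile regression, variable selection

## 1. Introduction

Sparse regularization makes it possible to fit models with more parameters than observations. Given i.i.d. data $(x_i,y_i)_{i=1}^n$ with $x_i\in\mathbb R^p$, and a loss $\ell(t,y)\ge0$ that is convex in $t$, we want to recover the minimizer $\beta_*$ of $\mathbb E\,\ell(x^\top\beta,y)$. For a set $J$ of observations, write
$$R_J(\beta)=\frac1{|J|}\sum_{i\in J}\ell(x_i^\top\beta,y_i).$$
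The $\ell_1$-penalized M-estimator minimizes $R_J(\beta)+\lambda\|\beta\|_1$.

In practice $\lambda$ is learned from the data. Split $J_0=\{1,\dots,n\}$ into $K\ge2$ folds $I_1,\dots,I_K$ whose sizes differ by at most one, and put $J_k=J_0\setminus I_k$. Cross-validation over a finite grid $\Lambda\subset(0,\infty)$ is the bilevel problem
$$
\begin{aligned}
\hat\lambda&\in\arg\min_{\lambda\in\Lambda}\widehat F_n(\lambda),\qquad \widehat F_n(\lambda)=\sum_{k=1}^K\frac{|I_k|}{n}R_{I_k}(\beta^{J_k}_\lambda),&&\text{(upper level)}\\
\beta^J_\lambda&\in\arg\min_{\beta\in\mathbb R^p}\ R_J(\beta)+\lambda\|\beta\|_1.&&\text{(lower level)}
\end{aligned}\tag{1.1}
$$
The estimator that is reported is the *refit* $\hat\beta=\beta^{J_0}_{\hat\lambda}$.

General theory for cross-validation controls the subsample estimators $\beta^{J_k}_{\hat\lambda}$ [11]. It does not control $\hat\beta$, which is never validated. Nor does it give $\ell_1$ bounds, or say which variables are selected.

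We approach these questions from the bilevel viewpoint of Chada, Schillings, Tong and Weissmann [6], who studied bilevel learning of Tikhonov parameters in inverse problems. They show that the learned *parameter* is close to a deterministic value, although the upper level loss is not convex. To do so, they exclude the outer parts of the parameter range and then use the shape of the loss on what remains. Accuracy on a new lower level problem follows from the location of the parameter. Our analysis of (1.1) has a similar outline, where the new lower level problem is the refit. Their closed formulas are not available here, so each step needs a different argument.

### 1.1. Motivating examples

#### 1.1.1. Example 1 – Binary response and quantile regression

Logistic regression uses $\ell(t,y)=\log(1+e^t)-yt$. Quantile regression at level $\tau_0$ uses the nondifferentiable loss $\ell(t,y)=(y-t)(\tau_0-\mathbf 1\{y\le t\})$. Both are well understood when $\lambda$ is set by theory [4, 18].

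For the cross-validated parameter, Chetverikov and Sørensen [8, Section 1] point out that both $\ell_1$ and $\ell_2$ error bounds are typically unknown. The only exception they know of is the square loss. They therefore develop another rule, in which cross-validation is a first step and $\lambda$ is then obtained from a bootstrap.

For the square loss, the closest work is that of Chetverikov, Liao and Chernozhukov [7]; see also [10, 15]. They obtain the optimal rates up to logarithmic factors. Their proof rests on the degrees of freedom formula of the Lasso, and it requires noise that is a smooth transformation of a Gaussian variable. It does not apply to the two losses above.

#### 1.1.2. Example 2 – Variable selection with the Lasso

For $\ell(t,y)=\frac12(y-t)^2$, the support of $\hat\beta$ is often used as an estimate of the support of $\beta_*$. The known results are discouraging. Tuning for prediction accuracy is not selection consistent [13, 14], and neither is the $K$-fold cross-validated Lasso in fixed dimension [9]. In classical linear models, Shao's consistency theorem needs a training fraction that tends to zero [16].

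In high dimensions, simulations show many false discoveries, and modified procedures have been proposed for this reason [20]. We are not aware of a theorem that decides whether ordinary $K$-fold cross-validation is selection consistent there.

### 1.2. Our contributions

Firstly, we answer the question of Example 1 for sub-Gaussian covariates. We define a critical parameter $\lambda_*$, below which the lower level solution is inaccurate. A training set is smaller than the full sample, so its critical parameter is larger, by the factor
$$\gamma=\sqrt{K/(K-1)}.$$
Cross-validation therefore returns a value that lies above $\lambda_*$ by a fixed proportion. This margin gives optimal error bounds and a sparsity bound for $\hat\beta$ (Theorem 2.4). The grid may contain arbitrarily small values.

Secondly, we prove that $\hat\lambda/\lambda_*\to\gamma$ for strong signals, and we find the exact first order risk of the refit (Theorem 3.2). Correlated covariates are allowed.

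Thirdly, we answer the question of Example 2 when the irrelevant covariates are independent of the rest. There is a sharp transition at $s=p^{1/K}$ (Theorem 3.3). To our knowledge, the second and third results are new even for the Lasso with Gaussian data.

Several ideas come from earlier work. For the Lasso with deterministic tuning, Bellec [2] identified the critical level $\sqrt{2\log(p/s)/n}$, a noise barrier below it, and the bias caused by large signals. Proposition 2.3 is a barrier of this kind. It is uniform in $\lambda$, covers nonsmooth losses, and concerns the Euclidean error, which is what validation controls. Our analysis above the critical level adapts arguments from [3, 4, 18], and the selection proof uses the primal–dual construction of [19]. That a fixed number of folds causes overpenalization is known in model selection [1].

### 1.3. Organization

Section 2 states the assumptions and the error bounds. Section 3 treats the limit of the learned parameter and variable selection. Section 4 discusses what remains open. The proofs for Sections 2 and 3 are in Appendices A and B.

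## 2. Error bounds for the cross-validated estimator

In this section we bound $\hat\lambda$ from below and deduce nonasymptotic bounds for the refit.

### 2.1. Setting

We write $\|\cdot\|$ for the Euclidean norm and $\|\cdot\|_0$ for the number of nonzero entries. The sub-Gaussian and subexponential norms are $\|\cdot\|_{\psi_2}$ and $\|\cdot\|_{\psi_1}$. The excess risk is
$$\mathcal E(z)=\mathbb E\big[\ell(x^\top(\beta_*+z),y)-\ell(x^\top\beta_*,y)\big].$$

The lower level problem always has a solution with at most $n$ nonzero entries. Indeed, minimizing the $\ell_1$ norm for given fitted values is a linear program, and one can take a basic solution. We let $\beta_\lambda^J$ be any solution with this property, chosen as a measurable function of the data in $J$.

**Assumption 2.1.** *For a constant $M\ge3$, the following hold.*

*(a) $\|x^\top z\|_{\psi_2}\le M\|z\|$ for all $z\in\mathbb R^p$.*

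*(b) The residual $\varepsilon=-\partial_t\ell(x^\top\beta_*,y)$ exists almost surely. It satisfies $\|\varepsilon\|_{\psi_2}\le M$, $\mathbb E[\varepsilon x]=0$ and $\sigma_j^2:=\mathbb E[\varepsilon^2x_j^2]\ge1/M$ for every coordinate $j$.*

*(c) Let $\omega(t)$ be the supremum of $|g+\varepsilon|$ over all subgradients $g$ of $\ell(\cdot,y)$ at points within distance $t$ of $x^\top\beta_*$. Then $\omega(t)\le M(1+t)$ and $\mathbb E\,\omega(t)\le Mt$ for all $t>0$.*

*(d) $\|z\|^2/M\le\mathcal E(z)\le M\|z\|^2$ whenever $\|z\|\le1/M$.*

Condition (c) allows kinks. Given (a) and $\mathbb E\,xx^\top\succeq I/M$, the other conditions hold, with a larger $M$, in the following models.

- Logit and probit models with $\|\beta_*\|$ bounded. Here $\omega(t)\le t$, and $\partial_t^2\ell$ is bounded below on compact sets.
- Quantile regression, when the conditional density of $y-x^\top\beta_*$ given $x$ is bounded above everywhere and bounded below near zero. Here $\omega(t)\le\mathbf 1\{|y-x^\top\beta_*|\le t\}$.
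- Linear regression with sub-Gaussian noise whose conditional variance is bounded below.

In the first two cases, the lower bounds in (b) and (d) follow by discarding an event of small probability and using the Cauchy–Schwarz inequality.

For an integer $1\le s\le p$, put
$$L=\log(ep/s),\qquad r=\sqrt{sL/n}.$$
The *critical parameter* $\lambda_*>0$ is the solution of
$$\sum_{j=1}^p\exp\Big(-\frac{n\lambda_*^2}{2\sigma_j^2}\Big)=\frac se.\tag{2.1}$$
It is of order $\sqrt{L/n}$, and it equals $\sigma\sqrt{2L/n}$ if all $\sigma_j$ equal $\sigma$.

**Assumption 2.2.** *There is a set $S$ of $s$ coordinates with $\sum_{j\notin S}|\beta_{*j}|\le\sqrt s\,r$. The grid $\Lambda$ is deterministic, has $\log|\Lambda|\le MsL$, and contains a point of $[2\lambda_*,M\lambda_*]$.*

This allows approximate sparsity. A geometric grid with a wide range contains such a point, so $s$ need not be known.

### 2.2. Analysis of the learned parameter and the refit

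Our main tool says that an accurate lower level solution cannot come from a subcritical parameter.

**Proposition 2.3.** *Let Assumptions 2.1 and 2.2 hold, and fix $A\ge1$ and $\delta\in(0,1)$. There are $c,C>0$, depending only on $M,K,A,\delta$, with the following property. If $sL^2\le cn$ and $p\ge Cs$, then with probability at least $1-Ce^{-csL}$,*
$$\|\beta_\lambda^{J_k}-\beta_*\|\le Ar\quad\Longrightarrow\quad\lambda\ge(1-\delta)\sqrt{n/|J_k|}\;\lambda_*$$
*for all $\lambda>0$ and $k=0,\dots,K$.*

Validation forces the subsample estimators to be accurate at $\hat\lambda$. The proposition then locates $\hat\lambda$, and this leads to our first main result.

**Theorem 2.4.** *Let Assumptions 2.1 and 2.2 hold, and fix $\delta\in(0,1)$. There are $c,C>0$, depending only on $M,K,\delta$, such that if $sL^2\le cn$, then with probability at least $1-Ce^{-csL}$,*
$$\|\hat\beta-\beta_*\|\le C\sqrt{\frac{s\log(ep/s)}n},\qquad\|\hat\beta-\beta_*\|_1\le Cs\sqrt{\frac{\log(ep/s)}n},\qquad\|\hat\beta\|_0\le Cs.$$
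*If $p\ge Cs$, then $\hat\lambda\ge(1-\delta)\gamma\lambda_*$ on the same event.*

**Remark 2.5.** These two rates are minimax in the Gaussian linear model [3]. That model is a special case of median regression, so the rates cannot be improved under our assumptions.

## 3. Regularization parameter and support recovery

In this section we show that the lower bound on $\hat\lambda$ is attained, and we determine the effect on the selected variables. We consider a sequence of problems with $n\to\infty$ and with $M$ and $K$ fixed. All other quantities may depend on $n$.

### 3.1. Consistency analysis for the learned parameter

**Assumption 3.1.** *Assumptions 2.1 and 2.2 hold, and so do the following.*

*(a) $L\to\infty$ and $sL^2/n\to0$.*

*(b) The support of $\beta_*$ is $S$, and $\beta_{\min}:=\min_{j\in S}|\beta_{*j}|$ satisfies $\beta_{\min}/\lambda_*\to\infty$.*

*(c) $\log|\Lambda|=o(sL)$. For all fixed $0<a<b$, the grid eventually meets $[a\lambda_*,b\lambda_*]$.*

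*(d) There are symmetric matrices $H$ such that, whenever $t_n\downarrow0$,*
$$\sup_{0<\|z\|\le t_n}\big|\mathcal E(z)-\tfrac12z^\top Hz\big|\big/\|z\|^2\to0.$$

Condition (d) holds in the three models of Section 2.1, provided that the conditional density in quantile regression is uniformly Lipschitz. Define
$$z_*=\arg\min_z\Big\{\tfrac12z^\top Hz+\sum_{j\in S}\operatorname{sign}(\beta_{*j})z_j+\sum_{j\notin S}|z_j|\Big\},\qquad h=\tfrac12z_*^\top Hz_*.\tag{3.1}$$
The vector $\lambda z_*$ is the first order bias caused by the penalty, and $h$ is of order $s$.

**Theorem 3.2.** *Under Assumption 3.1,*
$$\hat\lambda/\lambda_*\to\sqrt{K/(K-1)}\quad\text{in probability.}$$
*For every fixed $a>1/\gamma$,*
$$\mathcal E\big(\beta^{J_0}_{a\hat\lambda}-\beta_*\big)=\Big(a^2\frac K{K-1}+o_P(1)\Big)\lambda_*^2h.$$
*For every fixed $0<a<1/\gamma$, we have $\|\beta^{J_0}_{a\hat\lambda}-\beta_*\|/r\to\infty$ in probability.*

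The usual refit is the case $a=1$. Its excess risk thus exceeds that of the best parameter by a factor of at least $K/(K-1)$ asymptotically. For the Lasso with $x\sim\mathcal N(0,I)$ and independent $\mathcal N(0,\sigma^2)$ noise, the theorem gives
$$\|\hat\beta-\beta_*\|^2=(1+o_P(1))\,\frac K{K-1}\cdot\frac{2\sigma^2s\log(p/s)}n.$$
The last fraction is the sharp minimax risk [17].

The normalization in (1.1) matters. With summed rather than averaged losses, reusing the same penalty in the refit amounts to $a=1/\gamma^2$, and the optimal rate is lost.

### 3.2. Consistency analysis for the selected variables

Let $\hat S$ be the support of $\hat\beta$.

**Theorem 3.3.** *Let Assumption 3.1 hold. Suppose that $x_{S^c}$ is independent of $(x_S,y)$ and that its entries have mean zero and variance one. Then:*

*(i) $\big(|\hat S\setminus S|+|S\setminus\hat S|\big)/s\to0$ in probability.*

*Suppose in addition that $\log s/\log p\to\alpha\in[0,1)$ and $\log|\Lambda|=O(\log p)$.*

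*(ii) If $\alpha<1/K$, then $\mathbb P(\hat S\subset S)\to1$. If also $\beta_{\min}/r\to\infty$, then $\mathbb P(\hat S=S)\to1$.*

*(iii) If $\alpha>1/K$ and $\ell$ is differentiable in $t$, then $\mathbb P(\hat S\subset S)\to0$.*

The entries of $x_{S^c}$ may be dependent on each other, and so may those of $x_S$. The threshold comes from comparing two levels. With $\sigma^2=\mathbb E\varepsilon^2$, the learned parameter is close to $\gamma\sigma\sqrt{2\log(p/s)/n}$, while the largest score of an irrelevant covariate is close to $\sigma\sqrt{2\log p/n}$.

**Remark 3.4.** These limits are taken on the scale of $\log(p/s)$, and for $K=10$ the margin $\gamma-1$ is only about $0.054$. The theorem therefore does not conflict with the false discoveries seen in simulations of moderate size.

## 4. Conclusion

Locating the learned parameter gives error bounds for cross-validated M-estimators with smooth and nonsmooth convex losses. It also gives their exact risk for strong signals, and a sharp threshold for variable selection. Several questions remain.

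- Our sample size condition has one more logarithmic factor than is needed with theoretical tuning. It is used to exclude very small parameters in Proposition 2.3.
- We assume sub-Gaussian covariates, whereas [7, 8] allow heavier tails.
- The margin $\gamma-1$ vanishes as $K\to\infty$, so our results do not cover leave-one-out cross-validation.

## Appendix A. Proofs of the error bounds

Constants $c,C$ depend only on $M$, $K$ and any indicated subscripts. A statement holds *with high probability* (w.h.p.) if it holds with probability at least $1-Ce^{-csL}$ whenever $sL^2\le cn$. These last constants may also depend on the fixed parameters of the statement, and so may the meaning of "large $L$". The probability bound is vacuous when $sL$ is bounded. We may therefore assume that $sL$ is large and that $r$ is small.

We use Bernstein's inequality in the following form [5, Theorem 2.10]. If $\mathbb E|Z|^i\le\frac{i!}2a^2b^{i-2}$ for all integers $i\ge2$, then the mean of $m$ independent copies of $Z$ is within $a\sqrt{2t/m}+bt/m$ of $\mathbb EZ$ with probability at least $1-2e^{-t}$. One can always take $a$ and $b$ of order $\|Z\|_{\psi_1}$.

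### A.1. Formulas for the lower level problem

Let $J$ be one of $J_0,\dots,J_K$ and let $m=|J|$. Then $4n/9\le m\le n$. Write $\mathbb P_J$ for the average over $J$, and put $\mu=\sqrt{L/n}$, so that $r=\sqrt s\mu$. Define
$$b(t)=\ell(x^\top\beta_*+t,y)-\ell(x^\top\beta_*,y)+\varepsilon t,\qquad B(z)=\mathbb P_J\,b(x^\top z),\qquad\xi=\mathbb P_J[\varepsilon x],$$
$$N(z)=\|z\|+\|z\|_1/\sqrt s,\qquad\|z\|_J^2=\mathbb P_J(x^\top z)^2.$$
The function $B$ is convex and nonnegative, with $B(0)=0$ and $\mathbb EB(z)=\mathcal E(z)$.

The error $v_\lambda=\beta^J_\lambda-\beta_*$ maximizes
$$G(z)=\langle\xi,z\rangle-B(z)-\lambda\big(\|\beta_*+z\|_1-\|\beta_*\|_1\big).\tag{A.1}$$
In particular $G(v_\lambda)\ge0$. The optimality condition gives a vector $w$ with
$$w\in\partial B(v_\lambda),\qquad\xi-w\in\lambda\,\partial\|\cdot\|_1(\beta_\lambda^J).\tag{A.2}$$
By Assumption 2.2,
$$\|\beta_*+z\|_1-\|\beta_*\|_1\ge\|z\|_1-2\sqrt s\,(\|z\|+r).\tag{A.3}$$

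Let $\nu(t)=\sum_j\exp(-mt^2/(2\sigma_j^2))$. For $s\le q\le p$, define $\theta(q)>0$ by $\nu(\theta(q))=q/e$. Then $\theta(s)=\sqrt{n/m}\,\lambda_*\le\frac32\lambda_*$. Since $c\le\sigma_j^2\le C$,
$$cn(t'^2-t^2)\le\log\frac{\nu(t)}{\nu(t')}\le Cn(t'^2-t^2),\qquad0\le t\le t'.\tag{A.4}$$
Taking $t=0$ gives $c\mu\le\theta(s)\le C\mu$. It follows that for $s\le q\le q'\le p$,
$$\theta(q)-\theta(q')\ge c\mu\frac{\log(q'/q)}L,\qquad\theta(s)-\theta(q)\le C\mu\frac{\log(q/s)}L.\tag{A.5}$$

### A.2. Consistency analysis for the score

Let $T_q$ be the average of the $q$ largest numbers among $|\xi_1|,\dots,|\xi_p|$. We show that $T_q$ is close to $\theta(q)$, although the coordinates are dependent. We begin with a classical moderate deviation estimate.

**Lemma A.1.** *Let $\mu$ be small and $L$ large, and put $\zeta=C(\mu+L^{-1/2})$ for a suitable $C$. For $0<t\le\theta(s)+\mu$ and $i=1,2$,*
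$$\sum_j\mathbb P(|\xi_j|>t)\ge e^{-\zeta L}\nu(t),\qquad\sum_j\mathbb E(|\xi_j|-t)_+^i\le C(nt)^{-i}e^{\zeta L}\nu(t).$$

*Proof.* Since $\|\varepsilon x_j\|_{\psi_1}\le M^2$, the function $\kappa(a)=\log\mathbb Ee^{a\varepsilon x_j}$ has $|\kappa'''(a)|\le C$ for $|a|\le c$. Also $\kappa(0)=\kappa'(0)=0$ and $\kappa''(0)=\sigma_j^2$.

Use $u_+^i\le2a^{-i}e^{au}$ with $a=mt/\sigma_j^2$ and $u=\pm\xi_j-t$. This gives
$$\mathbb E(|\xi_j|-t)_+^i\le C(nt)^{-i}\exp\big(-mt^2/(2\sigma_j^2)+Cmt^3\big).$$
As $mt^3\le C\mu L$, the second claim follows.

For the first claim, let $\Delta=C'(\mu^2+n^{-1/2})\le\mu$, and tilt each summand of $\xi_j$ exponentially with parameter $a=(t+\Delta)/\sigma_j^2$. Under the tilted law, $\xi_j$ has mean $t+\Delta+O(\mu^2)$ and variance $O(1/n)$. For large $C'$, it lies in $(t,t+2\Delta)$ with probability at least $1/2$. Hence
$$\mathbb P(\xi_j>t)\ge\tfrac12e^{-m[a(t+2\Delta)-\kappa(a)]}\ge\tfrac12\exp\big(-mt^2/(2\sigma_j^2)-Cm\mu\Delta\big).$$
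Finally $m\mu\Delta\le C(\mu L+\sqrt L)$. ∎

**Lemma A.2.** *For every $\eta\in(0,1)$ there is $c_\eta\in(0,1]$ such that, for large $L$, w.h.p.*
$$|T_q-\theta(q)|\le\eta\mu\quad\text{for all integers }s\le q\le\bar q:=\min\{p,\lfloor c_\eta n/L\rfloor\}.$$

*Proof.* It suffices to prove the bound with $3\eta$ in place of $\eta$.

*Concentration.* We claim that there is $c'>0$, depending on $\eta$, such that
$$\mathbb P(|T_q-\mathbb ET_q|>\eta\mu)\le4e^{-c'qL}\qquad\text{if }s\le q\le p\text{ and }qL\le c'n.\tag{A.6}$$
We have $\sqrt qT_q=\max_u\langle\xi,u\rangle$, where $u$ runs over the vectors with $q$ nonzero entries, all equal to $\pm q^{-1/2}$. There are at most $e^{2qL}$ of them. Write $\varepsilon x^\top u=Z_u'+Z_u''$, where $Z'_u$ is the value clipped to $[-U,U]$, and set
$$Y'=\max_u(\mathbb P_J-\mathbb E)Z'_u,\qquad Y''=\max_u|(\mathbb P_J-\mathbb E)Z''_u|.$$
Then $|\sqrt qT_q-Y'|\le Y''$.

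The subexponential tail gives $\mathbb E|Z''_u|^i\le2e^{-U/M^2}i!\,M^{2i}$. By Bernstein's inequality and a union bound,
$$Y''\le C\big(e^{-cU}+\sqrt{qL/n}\big)\sqrt q\mu$$
with probability at least $1-2e^{-qL}$. Integrating the tail gives the same bound for $\mathbb EY''$. Choose $U$ large and $c'$ small, so that this bound is at most $\eta\sqrt q\mu/3$.

Changing one observation changes $Y'$ by at most $2U/m$. The bounded differences inequality [5, Theorem 6.2] gives
$$\mathbb P(|Y'-\mathbb EY'|>\eta\sqrt q\mu/3)\le2e^{-c\eta^2qL/U^2}.$$
This proves (A.6), after decreasing $c'$.

*Upper bound on the mean.* Take $t=\theta(q)+\eta\mu$. By (A.4), $\nu(t)\le qe^{-c\eta^2L}$. Since $\zeta$ is small, Lemma A.1 gives
$$\mathbb ET_q\le t+\frac1q\sum_j\mathbb E(|\xi_j|-t)_+\le t+\frac{C\mu}{\eta L}\le\theta(q)+2\eta\mu.$$

*Lower bound on the mean.* We may assume $t:=\theta(q)-\eta\mu>0$. Put $q^+=q\lceil2/c'\rceil$ and $c_\eta=c'/\lceil2/c'\rceil$. Let $Q$ be the number of $j$ with $|\xi_j|>t$. By (A.4) and Lemma A.1,
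$$\mathbb EQ\ge(q/e)\,e^{(c\eta^2-\zeta)L}\ge2q^+.$$
Since $Q\le p$, we get $q^+\le p$ and
$$\mathbb P(T_{q^+}\ge t)\ge\mathbb P(Q\ge q^+)\ge q^+/p\ge e^{1-L}>4e^{-c'q^+L}.$$
Comparing this with (A.6) for $q^+$ yields $\mathbb ET_q\ge\mathbb ET_{q^+}\ge t-\eta\mu$.

The lemma follows by summing (A.6) over $q$. ∎

### A.3. Uniform bounds for the loss

The next lemma replaces smoothness of the loss. The effect of kinks is a term that is linear in $N(z)$, and its coefficient can be made small.

**Lemma A.3.** *Fix $\eta\in(0,1]$ and $A\ge1$. The following hold w.h.p. For all $z$,*
$$|\langle\xi,z\rangle|\le CrN(z),\qquad\|z\|_J\le C\big(\|z\|+rN(z)\big).\tag{A.7}$$
*For all $z$ with $\|z\|\le c_\eta$ and $N(z)\le re^{sL}$,*
$$\frac{\|z\|^2}{2M}-\eta r(N(z)+r)\le B(z)\le C_\eta\big(\|z\|^2+r^2N(z)^2\big)+\eta r(N(z)+r).\tag{A.8}$$
*Finally,*
$$\sup_{N(z)\le Ar}|B(z)-\mathcal E(z)|\le\eta r^2.\tag{A.9}$$

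*Proof.* For $s\le q\le p$, take $\frac12$-nets of the unit spheres of all $q$-dimensional coordinate subspaces. This gives a symmetric set $\mathcal W_q$ of at most $e^{4qL}$ unit vectors, such that $2\operatorname{conv}\mathcal W_q$ contains every $q$-sparse unit vector. Sorting the entries of $z$ by size and splitting them into blocks of length $q$ shows that
$$z\in2\big(\|z\|+\|z\|_1/\sqrt q\big)\operatorname{conv}\mathcal W_q.$$
If $q=p$, the $\ell_1$ term can be dropped.

By Bernstein's inequality, w.h.p. $|\langle\xi,u\rangle|\le Cr$ on $\mathcal W_s$, and $\|u\|_J\le C$ on $\mathcal W_q$ for $q=\min\{p,\lfloor n/L\rfloor\}$. This proves (A.7).

For $\tau\in(0,1]$, let $b^\tau(t)$ be $b$ evaluated at $t$ clipped to $[-\tau,\tau]$, and let $B^\tau(z)=\mathbb P_Jb^\tau(x^\top z)$. By Assumption 2.1(c), $b^\tau$ is $\omega(\tau)$-Lipschitz and
$$0\le b(t)-b^\tau(t)\le(2M/\tau)\,t^2\,\mathbf 1\{|t|>\tau\}.\tag{A.10}$$
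In particular $0\le\mathcal E(z)-\mathbb EB^\tau(z)\le C\|z\|^3/\tau^2$.

Let $Z_\rho=\sup_{N(z)\le\rho}|B^\tau(z)-\mathbb EB^\tau(z)|$, and let $\chi_i$ be independent random signs. Symmetrization and the contraction principle [12, Lemma 6.3 and Theorem 4.12] each cost a factor of two. They give, for $t>0$,
$$\mathbb E\exp\Big(\frac{mtZ_\rho}{8\rho}\Big)\le\sum_{u\in\mathcal W_s}\mathbb E\exp\Big(t\sum_{i\in J}\chi_i\omega_i(\tau)x_i^\top u\Big).$$
The variable $Y=\chi\,\omega(\tau)x^\top u$ is centred. Since $\omega(\tau)\le2M$ and $\mathbb E\omega(\tau)\le M\tau$, the Cauchy–Schwarz inequality gives $\mathbb E[Y^2e^{|Y|}]\le C\sqrt\tau$. Hence $\mathbb Ee^{tY}\le e^{Ct^2\sqrt\tau}$ for $t\le1$.

Take $t=\tau^{-1/4}r$. The sum above is then at most $e^{CsL}$, so $Z_\rho\le C\tau^{1/4}r\rho$ with probability at least $1-e^{-sL}$. A union bound over $\rho=2^ir$ with $0\le i\le\lceil2sL\rceil$ shows that w.h.p.
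$$|B^\tau(z)-\mathbb EB^\tau(z)|\le C\tau^{1/4}r(N(z)+r)\qquad\text{whenever }N(z)\le re^{sL}.\tag{A.11}$$
Choose $\tau$ with $C\tau^{1/4}\le\eta$. Then (A.8) follows from (A.7), (A.10), (A.11) and Assumption 2.1(d).

For (A.9), choose $\tau$ with $C\tau^{1/4}(A+1)\le\eta/2$. It remains to bound $B-B^\tau$. By (A.10) and convexity,
$$\sup_{N(z)\le Ar}\big(B(z)-B^\tau(z)\big)\le\frac{8M}\tau\max_{u\in\mathcal W_s}\mathbb P_J\big(2Ar|x^\top u|-\tau/2\big)_+^2.$$
The summands have mean at most $C_{A,\tau}r^3$ and $\psi_1$-norm at most $C_Ar^2$. By Bernstein's inequality, the right side is at most $C_{A,\tau}r^3$ w.h.p. This proves (A.9), since $r$ is small. ∎

### A.4. Analysis above and below the critical parameter

By (A.7), the $q\ge s$ largest entries of $\xi$ have Euclidean norm at most $C\sqrt q\mu$. The remaining entries are at most $T_q$ in modulus. Together with (A.3), this gives
$$G(z)\le C\sqrt q\mu\|z\|+2\lambda\sqrt s(\|z\|+r)-(\lambda-T_q)\|z\|_1-B(z),\qquad s\le q\le p.\tag{A.12}$$

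**Lemma A.4.** *Fix $A\ge1$ and $\delta\in(0,1]$. W.h.p. the following hold for all $\lambda>0$, with $v=v_\lambda$.*

*(i) Any $z$ with $N(z)\le A(\|z\|+r)$ and $B(z)\le Ar(\|z\|+r)$ satisfies $N(z)\le C_Ar$.*

*(ii) If $N(v)\le Ar$, then $w$ in (A.2) satisfies $|\langle\xi-w,z\rangle|\le C_ArN(z)$ for all $z$.*

*(iii) If $\lambda\ge T_s+\delta\mu$, then $N(v)\le C_\delta(\|v\|+r)$. If also $\lambda\le A\mu$, then $N(v)\le C_{A,\delta}\,r$.*

*(iv) If $\lambda\ge T_s+\delta\mu$ and $N(v)\le Ar$, then $\|\beta^J_\lambda\|_0\le C_{A,\delta}\,s$.*

*Proof.* (i) Let $\rho=11MAr$ and suppose that $\|z\|>\rho$. Then $z'=\rho z/\|z\|$ has $N(z')\le2A\rho$ and, by convexity, $B(z')\le2Ar\rho$. Now (A.8) with $\eta=1$ gives $\rho^2/(2M)\le5Ar\rho$, which is false. So $\|z\|\le\rho$, and the claim follows.

(ii) For every $u$,
$$\langle w,u\rangle\le B(v+u)-B(v)\le B(v+u).\tag{A.13}$$
If $N(u)\le r$, this is at most $C_Ar^2$ by (A.8). Use homogeneity in $u$, and (A.7).

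(iii) Since $T_s\le C\mu$, we have $\lambda-T_s\ge c\delta(\lambda+\mu)$. By $G(v)\ge0$ and (A.12) with $q=s$,
$$c\delta(\lambda+\mu)\|v\|_1+B(v)\le C(\lambda+\mu)\sqrt s(\|v\|+r).$$
This gives the first claim, and the second then follows from (i).

(iv) Let $a$ be an integer, and suppose that $\|\beta_\lambda^J\|_0\ge(a^2+1)s$. Then there are $a^2s$ active coordinates with $|\xi_j|\le T_s$. By (A.2), they have $|w_j|\ge\delta\mu$. Let $u_j=\mu\operatorname{sign}(w_j)/a$ on these coordinates and $u_j=0$ elsewhere. Then $\|u\|=r$ and $N(u)=(1+a)r$. By (A.13) and (A.8) with $\eta=\delta/2$,
$$\delta ar^2\le C_\delta r^2\big[(A+1)^2+r^2(A+1+a)^2\big]+\tfrac\delta2(A+2+a)r^2.$$
This fails if $a$ is a large constant, depending on $A$ and $\delta$, and $r$ is small. ∎

To prove the barrier, we bound $G(v_\lambda)$ from below by a test vector and from above by the assumed accuracy.

*Proof of Proposition 2.3.* Fix a small $\eta$, and work on the events of Lemmas A.2 and A.3. Let $v=v_\lambda$ satisfy $\|v\|\le Ar$. We show that $\lambda\ge\theta(s)-C\eta\mu$, with $C$ independent of $\eta$. This suffices because $\theta(s)\ge c\mu$.

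We may assume $\lambda\le\theta(s)-6\eta\mu$. Let $q$ be the largest integer in $[s,\bar q]$ with $\theta(q)\ge\lambda+6\eta\mu$. Then $T_q\ge\lambda+5\eta\mu$ and $q\mu^2\le1$.

*A lower bound on $G(v)$.* For a small $a>0$, let $u_j=a\mu\operatorname{sign}(\xi_j)$ on the $q$ largest entries of $\xi$, and $u_j=0$ elsewhere. Then $\|u\|^2=a^2q\mu^2$ and $N(u)\le2arq/s\le re^{sL}$. By (A.8),
$$G(v)\ge G(u)\ge(T_q-\lambda)\|u\|_1-B(u)\ge(3\eta-5C_\eta a)\,aq\mu^2-r^2.$$
Choosing $a$ small in terms of $\eta$, we obtain
$$q\mu^2\le C_\eta\big(G(v)+r^2\big).\tag{A.14}$$

*A first upper bound.* Since $\|\beta^J_\lambda\|_0\le n$, we have $\|v\|_1\le\sqrt{\min\{2n,p\}}\,\|v\|+\sqrt sr$. By (A.3), (A.7) and $\lambda\le C\mu$,
$$G(v)\le C_A\mu^2\sqrt{s\min\{n,p\}}.\tag{A.15}$$
Hence $q\le C_{A,\eta}\sqrt{s\min\{n,p\}}$. As $sL^2/n$ and $s/p$ are small, it follows that $q+1\le\bar q$. The maximality of $q$ now gives
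$$\theta(q+1)<\lambda+6\eta\mu.\tag{A.16}$$

*A second upper bound.* Let $q'=\lceil(q+1)e^{C_1\eta L}\rceil$, where $C_1=7/c$ and $c$ is the constant in (A.5).

If $q'\le\bar q$, then (A.5) and (A.16) give $T_{q'}\le\theta(q')+\eta\mu\le\lambda$. So (A.12) yields $G(v)\le C_A\mu^2\sqrt{sq'}$.

If $q'>\bar q$, then $\min\{n,p\}\le C_\eta Lq'$. So (A.15) yields $G(v)\le C_{A,\eta}\mu^2\sqrt{sLq'}$.

In both cases (A.14) gives $q^2\le C_{A,\eta}sLq'$. For large $L$, this implies
$$q+1\le C_{A,\eta}\,sLe^{C_1\eta L}\le se^{2C_1\eta L}.$$
By (A.5), $\theta(q+1)\ge\theta(s)-C\eta\mu$. Together with (A.16), this completes the proof. ∎

### A.5. Summarizing argument

*Proof of Theorem 2.4.* A superscript $k$ refers to the set $J_k$. We first assume that $L$ is large.

*Step 1: a good grid point.* By Lemma A.2 and $\theta(s)\le\frac32\lambda_*$, w.h.p.
$$2\lambda_*\ge T^k_s+c\mu,\qquad k=0,\dots,K.\tag{A.17}$$
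Let $\lambda_0\in\Lambda\cap[2\lambda_*,M\lambda_*]$. Lemma A.4(iii) gives $\|v^k_{\lambda_0}\|\le Cr$ for all $k$.

*Step 2: validation.* Put $V_k(z)=R_{I_k}(\beta_*+z)-R_{I_k}(\beta_*)$. For $\|z\|\le1/M$, its summands $b(x^\top z)-\varepsilon x^\top z$ have $\psi_1$-norm at most $C\|z\|$. Let $z^k_\lambda$ be the projection of $v^k_\lambda$ onto the ball of radius $1/M$. It is independent of the data in $I_k$. By Bernstein's inequality, for $1\le t\le n$, with probability at least $1-2K|\Lambda|e^{-t}$,
$$|V_k(z_\lambda^k)-\mathcal E(z_\lambda^k)|\le C\|z_\lambda^k\|\sqrt{t/n}\qquad\text{for all }k\ge1\text{ and }\lambda\in\Lambda.\tag{A.18}$$

Take $t=(M+1)sL$. Then $V_k(v^k_{\lambda_0})\le Cr^2$. If $z_\lambda^k\ne v_\lambda^k$, then $V_k(z_\lambda^k)>0=V_k(0)$, and convexity gives $V_k(v_\lambda^k)\ge V_k(z_\lambda^k)$. So in all cases
$$V_k(v_\lambda^k)\ge\|z_\lambda^k\|^2/(2M)-Cr^2.$$
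The inequality $\widehat F_n(\hat\lambda)\le\widehat F_n(\lambda_0)$ now gives $\|z^k_{\hat\lambda}\|\le Cr$. Since $r$ is small,
$$\|v^k_{\hat\lambda}\|\le Cr,\qquad k=1,\dots,K.\tag{A.19}$$

*Step 3: the location of $\hat\lambda$.* Let $I_1$ be a largest fold, so that $\sqrt{n/|J_1|}\ge\gamma$. By (A.19) and Proposition 2.3, $\hat\lambda\ge(1-\delta)\gamma\lambda_*$. We may assume that $(1-\delta)\gamma\ge(1+\gamma)/2$. Lemma A.2 for $J_0$ then gives
$$\hat\lambda\ge T_s^0+c\mu.\tag{A.20}$$
By Lemma A.4(iii), the error $v=\hat\beta-\beta_*$ satisfies $N(v)\le C(\|v\|+r)$.

*Step 4: the refit.* If $\hat\lambda\le2\lambda_*$, Lemma A.4(iii) gives $N(v)\le Cr$.

Otherwise, put $v'=v^1_{\hat\lambda}$. By (A.17), (A.19) and Lemma A.4(iii), we have $N(v')\le Cr$. Apply (A.2) and Lemma A.4(ii) to $J_1$ to get
$$\hat\lambda\big(\|\beta_*+v'\|_1-\|\beta_*+v\|_1\big)\le\langle\xi^1-w^1,v'-v\rangle\le CrN(v-v').$$
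The inequality $G^0(v)\ge G^0(v')$, together with (A.7) and (A.8), now yields
$$B^0(v)\le B^0(v')+\langle\xi^0,v-v'\rangle+CrN(v-v')\le Cr(\|v\|+r).$$
Lemma A.4(i) gives $N(v)\le Cr$ in this case too.

This proves both error bounds. The sparsity bound follows from (A.20) and Lemma A.4(iv).

*Step 5: bounded $L$.* The steps above cover $L\ge L_0$ for some constant $L_0$. If $L<L_0$, then $p\le Cs$. The sparsity bound is then trivial, and $N(z)\le C\|z\|$ for every $z$.

From $G^k(v^k_{\lambda_0})\ge0$ we get $B^k(v^k_{\lambda_0})\le Cr\|v^k_{\lambda_0}\|$, so Lemma A.4(i) gives the conclusion of Step 1. Step 2 is unchanged. The comparison with $v'$ in Step 4 now applies for every value of $\hat\lambda$, because $N$ is equivalent to the Euclidean norm. ∎

## Appendix B. Proofs of parameter and support recovery

### B.1. Expansion of the lower level solution

Let Assumption 3.1 hold. The eigenvalues of $H$ eventually lie in $[c,C]$. Write $P(z)$ for the sum of the last two terms in the objective of (3.1), and put $g=-Hz_*$. Optimality of $z_*$ gives
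$$g_j=\operatorname{sign}(\beta_{*j})\text{ on }S,\qquad\|g\|_\infty\le1,\qquad P(z_*)=\langle g,z_*\rangle=-2h.$$
Thus $\|Hz_*\|\ge\sqrt s$ and $2h+\sum_{j\notin S}|z_{*j}|\le\sqrt s\|z_*\|$. It follows that
$$cs\le h\le Cs,\qquad N(z_*)+\|g\|\le C\sqrt s.$$
For fixed $\delta\in(0,1)$, Lemma A.1 with $i=2$ and (A.4) give
$$\sum_j\big(|\xi_j|-\theta(s)-\delta\mu\big)_+^2=o_P(r^2).\tag{B.1}$$

**Lemma B.1.** *Fix $A\ge1$ and $\delta\in(0,1)$.*

*(i) Uniformly over $\theta(s)+2\delta\mu\le\lambda\le A\mu$, we have $\|v_\lambda-\lambda z_*\|=o_P(r)$ and $\mathcal E(v_\lambda)=\lambda^2h+o_P(r^2)$.*

*(ii) With probability tending to one, $\|v_\lambda\|\le Ar$ implies $\lambda\le C_A\mu$.*

*Proof.* (i) Put $v=v_\lambda$ and $z=\lambda z_*$. By Lemmas A.2 and A.4(iii), $N(v)\le C_{A,\delta}r$ with probability tending to one. The same bound holds for $N(z)$. For every $u$,
$$0\le\|\beta_*+u\|_1-\|\beta_*\|_1-P(u)\le2\sum_{j\in S}(|u_j|-\beta_{\min})_+\le\frac{\|u\|^2}{2\beta_{\min}}.$$
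Together with (A.9) and Assumption 3.1(b),(d), this shows that
$$-G(u)=\tfrac12u^\top Hu+\lambda P(u)-\langle\xi,u\rangle+o_P(r^2)\qquad\text{for }u\in\{v,z\},$$
uniformly in $\lambda$. Since $Hz=-\lambda g$ and $P(z)=\langle g,z\rangle$, the inequality $G(v)\ge G(z)$ becomes
$$\tfrac12(v-z)^\top H(v-z)+\lambda\sum_{j\notin S}(|v_j|-g_jv_j)\le\langle\xi,v-z\rangle+o_P(r^2).\tag{B.2}$$

The set $S'=\{j:|g_j|>\delta/A\}$ is deterministic and has $O(s)$ elements. It contains $S$ and the support of $z$. Hence $\mathbb E\|\xi_{S'}\|^2=O(s/n)=o(r^2)$. By (B.1),
$$\langle\xi,v-z\rangle\le(\theta(s)+\delta\mu)\sum_{j\notin S'}|v_j|+o_P(r^2).$$
For $j\notin S'$ we have $\lambda(1-|g_j|)\ge\theta(s)+\delta\mu$. The last sum is therefore absorbed by the left side of (B.2). This gives $\|v-z\|=o_P(r)$, and the formula for $\mathcal E(v)$ follows.

(ii) We may assume $\lambda\ge2\lambda_*$. Then $N(v_\lambda)\le C_Ar$ by (A.17) and Lemma A.4(iii). At most $A^2r^2/\beta_{\min}^2=o(s)$ coordinates in $S$ are inactive. Apply Lemma A.4(ii) to the sign vector of $\beta^J_\lambda$ restricted to $S$. By (A.2), this gives $\lambda s/2\le C_Ar\sqrt s$. ∎

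### B.2. Consistency of the learned parameter

*Proof of Theorem 3.2.* Theorem 2.4 gives $\hat\lambda/\lambda_*\ge\gamma-o_P(1)$. By (A.19) and Lemma B.1(ii), $\hat\lambda\le C\mu$ with probability tending to one.

For $k\ge1$ we have $\theta^k(s)/\lambda_*\to\gamma$. Apply (A.18) with $t=\log|\Lambda|+\sqrt{sL}=o(sL)$, together with Lemma B.1(i). For fixed $\delta>0$ and $A\ge1$, this gives
$$\widehat F_n(\lambda)=R_{J_0}(\beta_*)+\lambda^2h+o_P(r^2)$$
uniformly over $\lambda\in\Lambda\cap[(\gamma+\delta)\lambda_*,A\mu]$. The grid eventually contains a point of $[(\gamma+\delta)\lambda_*,(\gamma+2\delta)\lambda_*]$, and $\lambda_*^2h\ge cr^2$. Hence $\mathbb P(\hat\lambda>(\gamma+3\delta)\lambda_*)\to0$. This proves the first claim.

The claim for $a>1/\gamma$ is Lemma B.1(i) with $J=J_0$ and $\lambda=a\hat\lambda$. The claim for $a<1/\gamma$ is Proposition 2.3 with $k=0$ and arbitrary fixed $A$. ∎

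### B.3. Application to variable selection

*Proof of Theorem 3.3.* Throughout, $J=J_0$ and $v=\hat\beta-\beta_*$. Theorem 2.4 gives $|S\setminus\hat S|\le Cr^2/\beta_{\min}^2$ with probability tending to one. This bound is $o(s)$, and it tends to zero if $\beta_{\min}/r\to\infty$. It remains to study $\hat S\setminus S$.

*Part (i).* By independence and Jensen's inequality, $\mathcal E(z)\ge\mathcal E(z_S)$, where $z_S$ is $z$ with its entries outside $S$ set to zero. Let $H_{SS^c}$ be the off-diagonal block of $H$. Apply Assumption 3.1(d) to small vectors with $\|z_{S^c}\|=a\|z_S\|$. This gives
$$a\|H_{SS^c}\|_{\rm op}\le Ca^2+o(1)$$
for every fixed $a\in(0,1)$. So this block tends to zero, and we may take $H$ to be block diagonal. Then $z_*$ and $Hz_*$ are supported on $S$.

Let $w$ be as in (A.2). Consider vectors $u$ supported outside $S$ with $N(u)\le2r$. Lemma B.1(i) gives $u^\top Hv=o_P(r^2)$, uniformly in $u$. For fixed $a\in(0,1)$, (A.9) and Assumption 3.1(d) then give
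$$a\langle w,u\rangle\le B(v+au)-B(v)\le Ca^2r^2+o_P(r^2).$$
Hence $\sup_u\langle w,u\rangle=o_P(r^2)$.

Fix $\delta,\eta\in(0,1)$ and put $q=\lceil\eta s\rceil$. If $q$ coordinates outside $S$ had $|w_j|\ge\delta\mu$, then taking $u_j=r\operatorname{sign}(w_j)/\sqrt q$ on them would give $\langle w,u\rangle\ge\delta\sqrt\eta\,r^2$. So only $o_P(s)$ such coordinates exist. By (B.1), only $o_P(s)$ coordinates have $|\xi_j|\ge\lambda_*+2\delta\mu$.

For small $\delta$, we have $\hat\lambda\ge\lambda_*+3\delta\mu$ with probability tending to one. Every $j\in\hat S\setminus S$ satisfies $|\xi_j-w_j|=\hat\lambda$, so it is of one of these two kinds. This proves (i).

*The two levels.* Put $\sigma^2=\mathbb E\varepsilon^2$. Then $\sigma_j=\sigma$ for $j\notin S$. The coordinates in $S$ contribute at most $se^{-cL}=o(s)$ to (2.1), so
$$\lambda_*=(1+o(1))\,\sigma\sqrt{2(1-\alpha)\log p/n}.$$
The proof of Lemma A.2 uses only Assumption 2.1(a),(b). We may apply it to the coordinates outside $S$, with $s$ and $q$ replaced by $1$. It gives $\max_{j\notin S}|\xi_j|=(1+o_P(1))\,\sigma\sqrt{2\log p/n}$. By Theorem 3.2,
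$$\frac{\hat\lambda}{\max_{j\notin S}|\xi_j|}\to\sqrt{\frac{K(1-\alpha)}{K-1}}\quad\text{in probability.}\tag{B.3}$$
The limit exceeds one if $\alpha<1/K$, and it is less than one if $\alpha>1/K$.

*The restricted problem.* For $\lambda\in\Lambda$ with $\lambda\le2\lambda_*$, let $\tilde v_\lambda$ maximize $G$ over vectors supported on $S$. Choose subgradients $d_i\in\partial b_i(x_i^\top\tilde v_\lambda)$ such that $\tilde w_\lambda=\frac1n\sum_id_ix_i$ satisfies the optimality condition on $S$. Both choices can be made as functions of $(x_{i,S},y_i)_{i\le n}$ alone.

We have $N(\tilde v_\lambda)\le2\|\tilde v_\lambda\|$, and $G(\tilde v_\lambda)\ge0$ gives $B(\tilde v_\lambda)\le Cr\|\tilde v_\lambda\|$ w.h.p. By Lemma A.4(i) and (A.7), $\|\tilde v_\lambda\|_J\le Cr$. With $\tau=\sqrt r$, Assumption 2.1(c) now yields
$$\frac1n\sum_id_i^2\le\mathbb P_J\,\omega(\tau)^2+\frac{4M^2}{\tau^2}\|\tilde v_\lambda\|_J^2=o_P(1),$$
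uniformly in $\lambda$.

Condition on $(x_{i,S},y_i)_{i\le n}$. For $j\notin S$, the variable $\tilde w_{\lambda,j}$ is then centred and sub-Gaussian, with variance proxy $Cn^{-2}\sum_id_i^2$. Since $\log|\Lambda|=O(\log p)$, a union bound gives
$$\max_\lambda\max_{j\notin S}|\tilde w_{\lambda,j}|=o_P(\lambda_*).\tag{B.4}$$
This covers $\lambda=\hat\lambda$, because $\hat\lambda\le2\lambda_*$ with probability tending to one.

*Part (ii).* By (B.3) and (B.4), with probability tending to one, the vector $\tilde g=(\xi-\tilde w_{\hat\lambda})/\hat\lambda$ has $|\tilde g_j|<1$ for all $j\notin S$. By convexity, the lower level objective at any $\beta$ exceeds its value at $\beta_*+\tilde v_{\hat\lambda}$ by at least $\hat\lambda(\|\beta\|_1-\langle\tilde g,\beta\rangle)$. This is positive unless $\beta$ is supported on $S$. Hence $\hat S\subset S$.

*Part (iii).* Suppose that $\hat S\subset S$. Then $v$ and $\tilde v_{\hat\lambda}$ both solve the restricted problem, so its objective is constant on the segment between them. Each convex summand is therefore affine on that segment. By differentiability, $b_i'(x_i^\top v)=d_i$ for all $i$, and so $w=\tilde w_{\hat\lambda}$.

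Condition (A.2) now requires $|\xi_j-\tilde w_{\hat\lambda,j}|\le\hat\lambda$ for all $j\notin S$. By (B.3) and (B.4), the probability of this event tends to zero. ∎
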